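\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\title[First integrals and inseparable maps in large characteristic]{First integrals in large characteristic and the rigidity of surfaces of general type under inseparable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

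\begin{document}

\begin{abstract}
In characteristic $p$, the first integrals of an integrable foliation of the plane form the function field of a surface. We prove that if this surface is of general type, and $p$ is large with respect to its geometric genus, then it is birational to the reduction of a quotient of the bidisk. The degree of the foliation is arbitrary. This follows from a rigidity theorem. If $S$ is a minimal surface of general type and $p$ is large with respect to $K_S^2$, then a purely inseparable image of $S$, under a map of degree $q>1$ that does not factor through Frobenius, has canonical volume at least $\varepsilon q$, where $\varepsilon>0$ depends only on $K_S^2$. The only exceptions come from finitely many families of product-quotient and Hilbert modular surfaces. The main tool is a lower bound for the volume of a $p$-closed foliation in terms of its canonical degree.
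\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Poincar\'e and Painlev\'e asked how the degree and the genus of a rational first integral of a complex plane foliation are related to the foliation. Lins Neto showed that the local data do not bound the degree \cite{LN}. His examples are quotients of linear foliations on abelian surfaces, and later work explained why they had to be so special. Pereira and Svaldi proved that limits of foliations of fixed degree with first integrals of bounded genus are transversely projective \cite{PS}. Huang, Liu and Zhang proved that a first integral of large degree forces an integrating factor of small degree, and deduced that algebraic integrability in the plane is decidable \cite{HLZ}.

The question takes another form over an algebraically closed field $k$ of characteristic $p>0$. There, a foliation of $\PP^2$ is algebraically integrable exactly when it is $p$-closed. Its first integrals then form a subfield of index $p$ of $k(\PP^2)$, the function field of a \emph{Zariski surface}, and the natural genus to consider is the geometric genus of this surface. Guillot, Mendes, Mendson and Puchuri determined which members of Lins Neto's families are $p$-closed \cite{GMMP}. For the member $\F^4_\infty$ and odd $p\equiv2\pmod 3$, the surface of first integrals is a K3 surface whose equation does not depend on $p$. The same construction gives surfaces of general type whose equations do not depend on $p$ (Example~\ref{ex:fermat}).

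Which integrable foliations have first integrals of bounded genus as $p$ grows? We show that, when the surface of first integrals is of general type, they all come from quotients of the bidisk. No bound on the degree of the foliation is needed. This is a case of a theorem on purely inseparable maps of arbitrary degree.

A \emph{bidisk quotient} is a complex projective surface birational to $(\HH\times\HH)/\Gamma$, where $\HH$ is the upper half-plane and $\Gamma$ is a lattice in $\mathrm{PSL}(2,\RR)^2$. It carries two \emph{tautological foliations}, induced by the factors. A \emph{bidisk family} consists of a finitely generated ring $R\subset\CC$, a smooth projective family of surfaces over $R$, and a relative foliation with isolated singularities on every fiber, such that the complex fiber is a bidisk quotient with a tautological foliation. A foliated surface over $k$ is a \emph{member} of the family if it is birational to the fiber at some homomorphism $R\to k$.

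A purely inseparable dominant rational map of surfaces $\phi\colon S\dashrightarrow Z$ is \emph{primitive} if its degree is greater than one and $k(Z)\not\subset k(S)^p$. The kernel of $\dd\phi$ is then a $p$-closed foliation. We write $\vol(K_Z)$ for the canonical volume. It is the self-intersection of the canonical class of the minimal model if $Z$ is of general type, and zero otherwise.

\begin{theorem}\label{thm:main}
For every $b$ there are a number $p_0$, a number $\varepsilon>0$ and finitely many bidisk families with the following property. Let $S$ be a minimal surface of general type with $K_S^2\le b$, over an algebraically closed field of characteristic $p\ge p_0$. Let $\phi\colon S\dashrightarrow Z$ be a primitive purely inseparable map of degree $q$. Then either
\[\vol(K_Z)\ge\varepsilon q,\]
or $(S,\ker\dd\phi)$ is a member of one of these families.
\end{theorem}

For foliations of the plane we obtain:

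\begin{corollary}\label{cor:plane}
For every $g$ there are a number $p_0$ and finitely many bidisk families with the following property. Let $\F$ be a $p$-closed foliation of $\PP^2$, of any degree, with $p\ge p_0$. Suppose that its field of first integrals is the function field of a surface $S$ of general type with $p_g(S)\le g$. Then $S$, with the foliation whose field of first integrals is $k(\PP^2)^p$, is a member of one of these families.
\end{corollary}

Outside the exceptional families, a surface is, up to Frobenius, the unique smallest one among those related to it by purely inseparable maps:

\begin{corollary}\label{cor:rigid}
In Theorem~\ref{thm:main}, take $p_0>b/\varepsilon$, and suppose that $S$ underlies no member of the exceptional families. Let $Z$ be a surface with a purely inseparable dominant rational map to or from $S$. Then $Z$ is birational to a Frobenius twist of $S$, or $\vol(K_Z)>b$. In particular, $S$ is not purely inseparably uniruled.
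\end{corollary}

\begin{corollary}\label{cor:arith}
Let $S$ be a surface of general type over a number field. If its geometric reduction is purely inseparably uniruled at infinitely many primes, then $S$ is a bidisk quotient for some complex embedding of the field.
\end{corollary}

The difficulty is that the $p$-closed foliations on a given surface form an unbounded family, so that they cannot be directly compared with complex ones. We attach to each of them a birational invariant $\vol(\G)$, and prove that it controls the canonical degree of the foliation.

\begin{theorem}\label{thm:ineq}
Let $\G$ be a $p$-closed foliation on a smooth projective surface $S$, with $p\ge67$. If $K_\G\cdot H>0$ for some nef divisor $H$, then
\[\vol(\G)\ge K_S\cdot K_\G-c_2(S).\]
\end{theorem}

No assumption is made on the singularities. Equality holds for the two fibrations of a product of curves of genus at least two. We prove Theorem~\ref{thm:ineq} in Section~\ref{sec:ineq}. In Section~\ref{sec:small} we use it to lift the foliations of small volume to characteristic zero, where the classification of McQuillan, Brunella and Mendes identifies them. In Section~\ref{sec:maps} we show that $\vol(\ker\dd\phi)$ bounds $\vol(K_Z)$ from below, whatever the degree of $\phi$.

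The study of inseparable maps through foliations goes back to Rudakov and Shafarevich \cite{RS} and Ekedahl \cite{Eke87}. Section~\ref{sec:maps} iterates their canonical bundle formula. The count of local contributions in Section~\ref{sec:ineq} is inspired by Tan's Chern numbers of complex foliations \cite{LT}. It refines van den Essen's proof of Seidenberg's theorem (see \cite[Ch.~1]{Bru}, and \cite{Pos} for positive characteristic). Constructions of Zariski surfaces from products of curves are well known; see \cite{KS}. Church used foliations and symmetric differentials to prove that certain product-quotient surfaces are not unirational \cite{Chu}. Our obstruction concerns only purely inseparable maps, but it needs no symmetric differentials.

The constants in Theorem~\ref{thm:main} are not effective. We do not classify the plane foliations whose surface of first integrals has Kodaira dimension less than two. Nor do our results settle the conjecture of Ekedahl, Shepherd-Barron and Taylor discussed in \cite{GMMP}, which puts no restriction on the genus.

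\section{The volume of a foliation}\label{sec:vol}

Surfaces are smooth, projective and connected unless otherwise stated. We refer to \cite{Bru} for background on foliations.

\subsection{Definitions}
A foliation $\G$ on a surface $S$ is a saturated invertible subsheaf of $T_S$, and $K_\G$ is its dual. It is locally generated by a vector field $v$ with isolated zeros. It is \emph{$p$-closed} if $v^{[p]}$ is a multiple of $v$. Taking first integrals gives a bijection between $p$-closed foliations and subfields of index $p$ of $L=k(S)$ that contain $L^p$. The Milnor numbers of the singular points add up to $c_2(T_S\otimes K_\G)$, that is,
\begin{equation}\label{eq:milnor}
\sum_P\mu(P)=K_\G^2-\delta(S,\G),\qquad\text{where}\quad\delta(S,\G)=K_S\cdot K_\G-c_2(S).
\end{equation}

Let $R_m(\G)$ be the space of rational sections of $mK_\G$ that are regular on every smooth model of $L$. It has the following concrete description. Fix $x\in L$ which is not a first integral. For a divisorial valuation $\nu$ of $L$, put $g(\nu)=\nu(v(x))$, where $v$ generates $\G$ at the generic point of the corresponding divisor. Then
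\begin{equation}\label{eq:Rm}
R_m(\G)=\{h\in L\mid \nu(h)+m\,g(\nu)\ge0\text{ for all }\nu\}.
\end{equation}
We define
\[\vol(\G)=\limsup_{m\to\infty}\frac{2\dim R_m(\G)}{m^2}.\]
Since $\bigoplus_m R_m(\G)$ is a domain, the upper limit may be computed along the multiples of any fixed integer. This birational invariant is at most the volume $\vol(K_\G)$ of the line bundle $K_\G$ on a given model.

In characteristic zero the two volumes agree on a reduced model. In characteristic $p$, every singular point of a $p$-closed foliation eventually gives rise to non-invariant divisors, and we must estimate the difference.

\subsection{Elementary singular points}
A singular point is \emph{elementary} if the linear part of $v$ is not nilpotent. If $v^{[p]}=fv$, the function $f$ is a unit at such a point. By \cite[Thm.~2]{RS}, there are then formal coordinates in which the foliation is generated by
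\begin{equation}\label{eq:normal}
x\,\partial_x+\lambda y\,\partial_y,\qquad\lambda\in\FF_p^*.
\end{equation}
In particular $\mu=1$. We call $\lambda$, defined up to inversion, the \emph{ratio} of the point.

A pair $(a,b)$ of coprime positive integers is \emph{resonant} if $b\equiv\lambda a\pmod p$. Two resonant pairs have determinant divisible by $p$, so at most one has $a,b<\sqrt p$. Put $\theta_0(\lambda)=1/(ab)$ if there is such a pair, and $\theta_0(\lambda)=0$ if there is none. Let
\[\theta(\lambda)=\min\Big\{1,\ \theta_0(\lambda)+\frac4{\sqrt p}\Big\}.\]

\begin{lemma}\label{lem:loss}
If all the singular points $P$ of the $p$-closed foliation $\G$ are elementary, with ratios $\lambda_P$, then
\[\vol(\G)\ge\vol(K_\G)-\sum_P\theta(\lambda_P).\]
\end{lemma}

\begin{proof}
Near a regular point of $\G$, the bundle $K_\G$ is generated by the differential of a regular function. Hence a regular section of $mK_\G$ remains regular along every divisor over that point.

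At a singular point, let $v$ be the generator (\ref{eq:normal}), and let $h\in k[[x,y]]$ be the value of the section on $v^{\otimes m}$. In the two charts $(x,t=y/x)$ and $(s=x/y,y)$ of the blow-up,
\[v=x\,\partial_x+(\lambda-1)t\,\partial_t=(1-\lambda)s\,\partial_s+\lambda y\,\partial_y.\]
If $\lambda\ne1$, then $v$ is still a generator. Its only zeros on the exceptional curve are the origins of the two charts, where it is again diagonal with nonzero eigenvalues. If $\lambda=1$, then $v$ vanishes to order one along the exceptional curve, and the foliation is regular near this curve.

It follows that repeatedly blowing up singular points produces only monomial valuations $\nu$, with $\nu(x)=a$ and $\nu(y)=b$ coprime and positive. The second case occurs exactly when $v$ annihilates $y^a/x^b$, that is, when $(a,b)$ is resonant. The section is then regular along the new curve if and only if $\nu(h)\ge m$. Thus the section is regular along all divisors over the point, provided that $h$ contains no monomial $x^iy^j$ with $ai+bj<m$ for a resonant pair $(a,b)$.

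We count these monomials. All of them satisfy $i+j<m$. The pairs with $a\ge\sqrt p$ give only monomials with $i<m/\sqrt p$ and $j<m$, and symmetrically for $b\ge\sqrt p$. The remaining pair, if there is one, gives $m^2/(2ab)+O(m)$ monomials. So the point imposes at most $\theta(\lambda)m^2/2+O(m)$ linear conditions on $H^0(S,mK_\G)$.
\end{proof}

Suppose that $p\ge67$ and $n\in\{2,3,6\}$. For $0<a,b<\sqrt p$ we have $0<b+na<7\sqrt p<p$. Hence $\theta_0(-n)=0$, and
\begin{equation}\label{eq:saddles}
\theta(-2),\ \theta(-3),\ \theta(-6)<\tfrac12.
\end{equation}

\section{The volume and the canonical degree}\label{sec:ineq}

In this section we prove Theorem~\ref{thm:ineq}. We assume that $p\ge67$ and that $\G$ is $p$-closed.

Blow up a singular point, and let $e\ge0$ be the order to which a local generator vanishes along the exceptional curve $E$. The canonical class of the foliation becomes $K_\G-eE$, that of the surface becomes $K_S+E$, and $c_2$ increases by one. With (\ref{eq:milnor}), we find that
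\begin{equation}\label{eq:blow}
\delta\text{ changes by }e-1,\qquad\textstyle\sum\mu\text{ changes by }1-e-e^2.
\end{equation}
If the linear part is zero, then $e\ge1$, and $\delta$ does not decrease. It does decrease at a nonzero nilpotent linear part, and the next lemma provides the compensation.

\subsection{Nilpotent singular points}

\begin{lemma}\label{lem:nilp}
At a singular point with nonzero nilpotent linear part, one of the following holds.
\begin{enumerate}
\item[(I)] Two successive blow-ups, with $e=0,1$, produce an elementary point of ratio $-2$.
\item[(II)] Three successive blow-ups, with $e=0,0,1$, produce three elementary points, of ratios $-2$, $-3$ and $-6$, and no other singular point.
\end{enumerate}
In both cases the next-to-last exceptional curve $C$ satisfies $C^2=-2$ and $K_\G\cdot C=-1$, and its only singular point is the point of ratio $-2$.
\end{lemma}

\begin{proof}
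Write $v=(y+A)\partial_x+B\,\partial_y$, with $A$ and $B$ of order at least two. Let $\beta$ be the coefficient of $x^2$ in $B$. The first blow-up has $e=0$, and the only singular point on its exceptional curve is the origin of the chart $y=xt$. There,
\[v(x)=x\big(t+O(x)\big),\qquad v(t)=-t^2+\beta x+x\cdot O(x,t).\]
Blow up this point. In the chart $x=st$, the first exceptional curve is $s=0$ and the second is $t=0$.

If $\beta=0$, then
\[v(s)=st\big(2+O(s,t)\big),\qquad v(t)=t^2\big(-1+O(s,t)\big).\]
So $e=1$, and the two curves meet at an elementary point of ratio $-2$. This is case~(I).

If $\beta\ne0$, the second center has the nonzero nilpotent linear part $\beta x\,\partial_t$. So $e=0$ again, and the only singular point on the second curve is $s=t=0$. There, omitting terms of order at least two in the parentheses,
\[v(s)=s(2t-\beta s+\cdots),\qquad v(t)=t(\beta s-t+\cdots).\]
Blow up once more. In the chart $t=sz$,
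\[v/s=s\big(2z-\beta+O(s)\big)\partial_s+z\big(2\beta-3z+O(s)\big)\partial_z.\]
Thus $e=1$. The singular points in this chart are $z=0$, with eigenvalues $-\beta$ and $2\beta$, and $z=2\beta/3$, with eigenvalues $\beta/3$ and $-2\beta$. The first of them lies on the second exceptional curve. The origin of the other chart is singular, with eigenvalues $-1$ and $3$. This is case~(II).

In both cases, $C$ had self-intersection $-1$, degree zero for $K_\G$, and a single singular point, before the last blow-up. That blow-up is centered at this point and has $e=1$, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ineq}}
We repeat the following moves while there is a singular point which is not elementary. If its linear part is zero, we blow it up once. If not, we perform the blow-ups of Lemma~\ref{lem:nilp}.

Each move lowers the sum of the Milnor numbers of the non-elementary points. For the first kind of move this follows from (\ref{eq:blow}). A move of type (I) preserves the total sum and creates an elementary point. A move of type (II) leaves only elementary points. The process therefore ends, with a foliated surface $(S',\G')$ all of whose singular points are elementary.

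Let $n_1$ and $n_2$ be the numbers of moves of types (I) and (II). By (\ref{eq:blow}),
\begin{equation}\label{eq:delta}
\delta(S',\G')\ge\delta(S,\G)-n_1-2n_2.
\end{equation}
Elementary points are never blown up. So the $n_1+3n_2$ points given by Lemma~\ref{lem:nilp} are distinct singular points of $\G'$. Since $\theta\le1$ at all singular points, (\ref{eq:saddles}) gives
\begin{equation}\label{eq:gain}
\sum_P\big(1-\theta(\lambda_P)\big)\ge\tfrac12(n_1+3n_2).
\end{equation}

For the same reason, no later center lies on one of the $n_1+n_2$ curves $C$ of the lemma. On $S'$ these curves are pairwise disjoint, and still satisfy $C^2=-2$ and $K_{\G'}\cdot C=-1$. The divisor $D=K_{\G'}-\frac12\sum C$ thus has
\[D^2=K_{\G'}^2+\tfrac12(n_1+n_2).\]
Its intersection with the pull-back of $H$ is $K_\G\cdot H>0$. By Serre duality, $h^2(mD)=0$ for large even $m$. The Riemann--Roch theorem gives $\vol(K_{\G'})\ge\vol(D)\ge D^2$.

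All the Milnor numbers of $\G'$ equal one. By Lemma~\ref{lem:loss} and (\ref{eq:milnor}), and then by (\ref{eq:delta}) and (\ref{eq:gain}),
\[
\vol(\G)\ge\delta(S',\G')+\tfrac12(n_1+n_2)+\sum_P\big(1-\theta(\lambda_P)\big)\ge\delta(S,\G).
\]
This proves the theorem. \qed

\section{Foliations of small volume}\label{sec:small}

\subsection{The results we use}
We will need the following known facts.
\begin{enumerate}
\item[(a)] If $S$ is a minimal surface of general type in positive characteristic, then $|5K_S|$ defines a birational morphism onto its image \cite{Eke88}, and $K_S^2\ge2p_g(S)-4$ \cite{Lie}. With Noether's formula, the latter gives $c_2(S)\le5K_S^2+36$.
\item[(b)] The integral surfaces of bounded degree in a fixed projective space, over all algebraically closed fields, have finitely many Hilbert polynomials \cite[\S2]{Gro}. They are thus geometric fibers of a family over a scheme of finite type over $\ZZ$.
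\item[(c)] In characteristic zero, every foliation becomes \emph{reduced} after finitely many blow-ups: each singular point is elementary, and its ratio is not a positive rational number \cite[Ch.~1]{Bru}.
\item[(d)] Let $\G$ be a reduced complex foliation such that $K_\G$ is not big. Then $\G$ is birational to a rational or elliptic fibration, a Riccati or turbulent foliation, a finite quotient of a foliation generated by a global vector field, an isotrivial fibration of genus at least two, or a Hilbert modular foliation \cite{McQ,Men}, \cite[Ch.~9]{Bru}.
\end{enumerate}
In (d), a Hilbert modular foliation is a tautological foliation for an irreducible lattice, cocompact or not. Only the last two classes occur on surfaces of general type. An isotrivial fibration on such a surface is birational to a projection of $(C_1\times C_2)/G$, where $G$ is finite and both curves have genus at least two. Hence \emph{a reduced foliation with non-big canonical bundle on a complex surface of general type is a tautological foliation of a bidisk quotient.}

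\subsection{Passing to characteristic zero}

\begin{proposition}\label{prop:limit}
Let $S_i$ be minimal surfaces of general type with $K_{S_i}^2\le b$, over algebraically closed fields $k_i$ of characteristics $p_i\to\infty$. Let $\G_i$ be $p_i$-closed foliations on them with $\vol(\G_i)\to0$. Then infinitely many of the pairs $(S_i,\G_i)$ are members of a single bidisk family.

If the $S_i$ are reductions of one surface over a number field, then this surface is a bidisk quotient for some complex embedding of the field.
\end{proposition}

\begin{proof}
\emph{The pairs are birationally bounded.} We may assume that $p_i\ge67$ and $\vol(\G_i)\le1$. For the moment we omit the index $i$. Either $K_S\cdot K_\G\le0$, or Theorem~\ref{thm:ineq} applies with $H=K_S$. In both cases, by (a),
\begin{equation}\label{eq:bound}
K_S\cdot K_\G\le5b+37.
\end{equation}

Let $A=5K_S$. The image of $S$ under $|A|$ has degree at most $25b$, so we may place it in $\PP^N$ with $N=25b+1$. Choose coordinates such that $x=X_1/X_0$ and $y=X_2/X_0$ satisfy $\dd x\wedge\dd y\ne0$ on $S$. If $v$ is a local generator of $\G$, then
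\[s_1=X_0^2\,v(x),\qquad s_2=X_0^2\,v(y)\]
define global sections of $K_\G+2A$, not both zero. Let $V\subset\PP^N\times\PP^1$ be the closure of the image of $S$ under the map $\big((X_0:\dots:X_N),(s_1:s_2)\big)$. It is birational to $S$, and on it the foliation is given by the form
\begin{equation}\label{eq:form}
s_1\,\dd y-s_2\,\dd x.
\end{equation}
On a model where $(s_1:s_2)$ is a morphism, let $M$ be the pull-back of $\OO_{\PP^1}(1)$. Then $M^2=0$, and $A\cdot M\le A\cdot(K_\G+2A)$ because $A$ is nef. The degree of $V$ in the Segre embedding is $(A+M)^2$. By (\ref{eq:bound}), it is bounded in terms of $b$.

\emph{The limit foliation.} By (b), the surfaces $V_i$ are the fibers, at $k_i$-points $t_i$, of a family over a scheme $T$ of finite type over $\ZZ$. Replace $T$ by a minimal closed subset containing $t_i$ for infinitely many $i$, with its reduced structure, and discard the other indices. Then $T$ is integral, and
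\begin{equation}\label{eq:generic}
\text{every nonempty open subset of $T$ contains $t_i$ for all large $i$.}
\end{equation}
As $p_i\to\infty$, the generic point of $T$ has characteristic zero. We may shrink $T$, or replace it by an integral finite cover and lift the points $t_i$, without losing (\ref{eq:generic}). We will do so freely, and write $T=\operatorname{Spec}R$ with $R\subset\CC$ finitely generated.

By (\ref{eq:generic}), the geometric generic fiber is an integral surface on which (\ref{eq:form}) defines a foliation. By (c), it has a smooth projective model $X$ on which this foliation, $\G$, is reduced. We spread out $(X,\G)$ to a smooth projective family over $R$, whose fiber $(X_i,\G_i)$ at $t_i$ is birational to $(S_i,\G_i)$. We may assume that the singular locus is supported on finitely many disjoint sections. We may also assume that, along each section, the linear part of a generator has eigenvalues in $R$, one of which is a unit. Let $\lambda_1,\dots,\lambda_n\in R$ be the ratios, with this unit as denominator. None of them is a positive rational number.

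The surface $X$ is of general type. Otherwise it would be ruled, or have a minimal model with semiample canonical class of square zero. Either property passes to the fibers over a nonempty open subset of $T$, in contradiction with (\ref{eq:generic}).

\emph{The bundle $K_\G$ is not big.} The singular points of $\G_i$ on $X_i$ are elementary, with ratios $\lambda_j(t_i)$. For fixed positive integers $a$ and $a'$, the element $a\lambda_j-a'$ of $R$ is nonzero. By (\ref{eq:generic}), it does not vanish at $t_i$ for large $i$. So any fixed pair is resonant for only finitely many $i$, and $\theta(\lambda_j(t_i))\to0$.

By upper semicontinuity, $h^0(X_i,mK_{\G_i})\ge h^0(X,mK_\G)$ for all $m$. Lemma~\ref{lem:loss} now gives
\[\vol(\G_i)\ge\vol(K_\G)-\sum_{j=1}^n\theta(\lambda_j(t_i)).\]
Letting $i\to\infty$, we obtain $\vol(K_\G)=0$. By (d), the family over $R$ is a bidisk family. This proves the first assertion.

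For the second, let $W\subset\PP^N$ be the $5$-canonical image of the given surface, spread out over a localization of the ring of integers. Choose $x$ and $y$ once and for all. For large $i$, the surface $V_i$ lies in the reduction of $W\times\PP^1$ and projects birationally onto the reduction of $W$. We take $T$ inside the Hilbert scheme of $W\times\PP^1$ over this ring. By (\ref{eq:generic}), the generic fiber also projects birationally onto $W$. So $X$ is birational to the base change of the given surface by the embedding induced by $R\subset\CC$.
\end{proof}

\begin{theorem}\label{thm:gap}
For every $b$ there are $p_0$, $\varepsilon_0>0$ and finitely many bidisk families with the following property. Let $S$ be a minimal surface of general type with $K_S^2\le b$ in characteristic $p\ge p_0$. If $\G$ is a $p$-closed foliation on $S$ with $\vol(\G)<\varepsilon_0$, then $(S,\G)$ is a member of one of these families.
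\end{theorem}

\begin{proof}
Membership in a family does not depend on the embedding of $R$ in $\CC$. If we forget this embedding, there are countably many bidisk families up to isomorphism. Enumerate them. If the statement were false, then for each $i$ there would be a pair $(S_i,\G_i)$, with $K_{S_i}^2\le b$, $p_i\ge i$ and $\vol(\G_i)<1/i$, which is not a member of any of the first $i$ families. This contradicts Proposition~\ref{prop:limit}.
\end{proof}

\section{Purely inseparable maps}\label{sec:maps}

\subsection{The growth of the canonical volume}
A primitive map of degree $p^r$ is a composition of $r$ quotients by foliations. We have no control over the singularities of the intermediate ones, and so we compare them one valuation at a time.

\begin{proposition}\label{prop:growth}
Let $S$ be a surface of non-negative Kodaira dimension in characteristic $p>0$. Let $\phi\colon S\dashrightarrow Z$ be a primitive purely inseparable map of degree $q$, and let $\G=\ker\dd\phi$. Then
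\[\vol(K_Z)\ge\frac{(q-1)^2}{q}\vol(\G).\]
\end{proposition}

\begin{proof}
Let $L=k(S)$, $M=k(Z)$ and $q=p^r$. Put $L_i=M\cdot L^{p^i}$. The field $L_1$ contains $L^p$ strictly, because $\phi$ is primitive. It differs from $L$, for otherwise $L=L_i$ for all $i$, and then $L=M$. So $L_1$ has index $p$ in $L$, and it is the field of first integrals of $\G$.

Choose $x\in L\setminus L_1$ and $y\in M\setminus L^p$, so that $\dd x\wedge\dd y\neq0$. Iterating the equality $L=M(x)\cdot L^p$ gives $L=M(x)$. Hence $L_i=M(x_i)$, where $x_i=x^{p^i}$, and
\[L=L_0\supset L_1\supset\dots\supset L_r=M\]
is a chain of extensions of degree $p$. For $i<r$, let $\G_i$ be the foliation of $L_i$ whose field of first integrals is $L_{i+1}$. For $i\le r$, let $\omega_i=\dd x_i\wedge\dd y\in\Omega^2_{L_i/k}$.

Fix a divisorial valuation $\nu$ of $L$, and let $\OO_i$ be the ring of its restriction to $L_i$. We use $\nu$ on all these fields, without renormalizing it. Let $\kappa_i$ be the value of $\nu$ on the coefficient of $\omega_i$ with respect to a generator of $\Omega^2_{\OO_i/k}$. For $i<r$, let $g_i=\nu(v_i(x_i))$, where $v_i$ generates $\G_i$ over $\OO_i$. We claim that
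\begin{equation}\label{eq:step}
\kappa_{i+1}=\kappa_i+(p-1)g_i\quad(i<r),\qquad g_{i+1}\ge p\,g_i\quad(i<r-1).
\end{equation}

There are $u\in\OO_i$ and $w\in\OO_{i+1}$ such that $\dd u,\dd w$ is a basis of $\Omega^1_{\OO_i/k}$, and $\dd(u^p),\dd w$ is a basis of $\Omega^1_{\OO_{i+1}/k}$. Indeed, $\OO_i$ is finite over $\OO_{i+1}$, so there are two cases.
\begin{itemize}
\item The ramification index is $p$ and the residue fields coincide. We take for $u$ a uniformizer of $\OO_i$, and for $w$ a lift of a separating element of the residue field.
\item The ramification index is one, and the residue field of $\OO_{i+1}$ is the field of $p$-th powers of that of $\OO_i$. We take for $w$ a uniformizer of $\OO_{i+1}$, and for $u$ a lift of a separating element of the residue field of $\OO_i$.
\end{itemize}
We have $L_{i+1}=L_i^p(w)$, so that $\partial_u$ generates $\G_i$. In $\Omega^1_{L_i/k}$, write
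\[\dd x_i=A\,\dd u+B\,\dd w,\qquad\dd y=C\,\dd w.\]
Then $g_i=\nu(A)$ and $\kappa_i=\nu(AC)$.

Transport the first equality to $L_i^p$ by Frobenius, and map it to $\Omega^1_{L_{i+1}/k}$, where $\dd(w^p)=0$. We get
\begin{equation}\label{eq:frob}
\dd x_{i+1}=A^p\,\dd(u^p).
\end{equation}
The coefficient of $\dd w$ in $\dd y\in\Omega^1_{L_{i+1}/k}$ is still $C$, as one sees by mapping to $\Omega^1_{L_i/k}$. Thus $\omega_{i+1}=A^pC\,\dd(u^p)\wedge\dd w$. This shows inductively that all the $\omega_i$ are nonzero, and proves the first formula in (\ref{eq:step}). By (\ref{eq:frob}), $v_{i+1}(x_{i+1})=A^p\,v_{i+1}(u^p)$. As $v_{i+1}(u^p)\in\OO_{i+1}$, the second formula follows.

From (\ref{eq:step}) we obtain, for every $\nu$,
\begin{equation}\label{eq:total}
\kappa_r\ge\kappa_0+(q-1)g_0.
\end{equation}

Let $\pi\colon Y\to Z$ be the normalization of $Z$ in $L$, and let $K_Z$ be the divisor of $\omega_r$. The coefficient of a prime divisor of $Y$ in $\pi^*K_Z$ is the corresponding number $\kappa_r$. For sufficiently divisible $n$, choose a nonzero regular pluricanonical form $f\omega_0^{\otimes n}$ on $S$. It is regular on every smooth model, so $\nu(f)+n\kappa_0\ge0$ for all $\nu$. By (\ref{eq:Rm}) and (\ref{eq:total}), multiplication by $f$ gives an injection
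\[R_{(q-1)n}(\G)\longrightarrow H^0(Y,n\pi^*K_Z).\]
Hence $\vol(\pi^*K_Z)\ge(q-1)^2\vol(\G)$. Since $\pi$ is finite of degree $q$, the left-hand side equals $q\vol(K_Z)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p_0$, $\varepsilon_0$ and the families of Theorem~\ref{thm:gap}, and put $\varepsilon=\varepsilon_0/4$. If $(S,\ker\dd\phi)$ is not a member of one of the families, then $\vol(\ker\dd\phi)\ge\varepsilon_0$. By Proposition~\ref{prop:growth}, $\vol(K_Z)\ge\varepsilon_0(q-1)^2/q\ge\varepsilon q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
We may take $S$ minimal. It is unirational, so its first Betti number is zero and $c_2(S)>0$. By Noether's formula, $K_S^2<12\chi(\OO_S)\le12(g+1)$. The inclusion $k(\PP^2)^p\subset k(S)$ has degree $p$, and so defines a primitive map from $S$ onto a rational surface. We apply Theorem~\ref{thm:main} with $b=12(g+1)$.
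\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:rigid} and~\ref{cor:arith}]
Let $Z$ have a purely inseparable dominant rational map to or from a surface $S$. The two function fields then have the same perfect closure. Let $n\in\ZZ$ be the least integer such that $M=k(Z)^{p^n}$ is contained in $k(S)$. Then $M\not\subset k(S)^p$, and $M$ is the function field of a Frobenius twist $Z'$ of $Z$, which has the same canonical volume as $Z$. So either $Z$ is birational to a Frobenius twist of $S$, or there is a primitive map $S\dashrightarrow Z'$.

In the second case, under the hypotheses of Corollary~\ref{cor:rigid}, Theorem~\ref{thm:main} gives $\vol(K_Z)\ge\varepsilon p>b$. This proves that corollary.

If $S$ is of general type and $Z$ is ruled, only the second case is possible. Proposition~\ref{prop:growth} then gives a $p$-closed foliation of volume zero on $S$. In Corollary~\ref{cor:arith}, we extend the number field and pass to a minimal model. Almost all its reductions are minimal of general type, with the same $K^2$. The result follows from the second assertion of Proposition~\ref{prop:limit}.
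\end{proof}

\subsection{The exceptions do occur}

\begin{example}\label{ex:fermat}
Let $n\ge3$, and let $p$ be an odd prime with $p\equiv-1\pmod n$. Let $C$ be the Fermat curve $a^n+b^n=1$. The group $G=\mu_n^2$ acts on $C$, and diagonally on $C\times C$. Put $x=a_1/a_2$, $y=b_1/b_2$ and $u=a_2^n$. From $x^nu+y^n(1-u)=1$ we get
\[u=\frac{1-y^n}{x^n-y^n}.\]
So $k(C\times C)=k(x,y)(a_2,b_2)$ has degree at most $n^2$ over $k(x,y)$, and $k(x,y)$ is the field of $G$-invariants. The second projection induces the foliation $\F$ of $\PP^2$ by the level curves of $u$. For $n=3$, it is Lins Neto's foliation $\F^4_\infty$, in the notation of \cite{GMMP}.

The first integrals of $\F$ are the $G$-invariant elements of $k(a_1^p,b_1^p,a_2,b_2)$. As $p\equiv-1\pmod n$, the functions $X=a_1^pa_2$ and $Y=b_1^pb_2$ are among them. By the same degree count, $X$, $Y$ and $u$ generate the whole field. With $u'=a_1^{pn}$, we have $X^n=uu'$ and $Y^n=(1-u)(1-u')$. Setting $w=u-u'$, we find that the surface of first integrals is the double plane
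\[w^2=(1+X^n-Y^n)^2-4X^n.\]
Its branch curve is the preimage, under the $n$-th power map, of a conic tangent to the three coordinate lines. It has degree $2n$, and its singularities are $3n$ points of type $A_{n-1}$. The minimal resolution is therefore a K3 surface for $n=3$. For $n\ge4$, it is a minimal surface of general type with $K^2=2(n-3)^2$.

Thus a fixed surface of general type can be a Zariski surface for infinitely many $p$, and the bidisk families cannot be removed from Theorem~\ref{thm:main} or from Corollary~\ref{cor:plane}.
\end{example}

\end{document}
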